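\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\def\RR{{\mathbb R}}
\def\one{{\mathbf 1}}
\def\ee{{\mathbf e}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{Def}[thm]{Definition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{question}[thm]{Question}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\begin{document}

\title{Optimal Lipschitz regularity for conformally invariant degenerate elliptic equations without convexity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that continuous viscosity solutions of degenerate elliptic equations for the eigenvalues of the Schouten tensor are locally Lipschitz on any Riemannian manifold. In dimension three no structural assumption is needed. In higher dimensions the result covers every equation defined by a cone, a convex set, the complement of a convex set, or a semialgebraic set. For cones on Euclidean domains we obtain a gradient estimate which is sharp up to a factor of two, and a Harnack inequality with the sharp exponent. An explicit example shows that, without convexity, Lipschitz regularity cannot be improved.
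\end{abstract}

\section{Introduction}

This paper concerns the interior regularity of continuous viscosity solutions of conformally invariant equations of second order, under as little structure as possible beyond degenerate ellipticity.

Let $(M,g)$ be a smooth Riemannian manifold of dimension $n\ge3$ with Schouten tensor $A_g$. For $u>0$ we write $g_u=u^{\frac4{n-2}}g=e^{-2\psi}g$. Then
\[
A_{g_u}=A[\psi]:=\nabla^2\psi+d\psi\otimes d\psi-\tfrac12|\nabla\psi|^2g+A_g ,
\]
and we denote by $\lambda(A_{g_u})$ the eigenvalues of this tensor with respect to $g_u$. On a Euclidean domain they are the eigenvalues of the conformal Hessian $A^u$. Let $\Gamma_n=(0,\infty)^n$ and $\Gamma_1=\{\lambda\in\RR^n:\sum\lambda_i>0\}$. We call $\Sigma\subset\RR^n$ an \emph{elliptic set} if it is open, invariant under permutations of the coordinates, and
\[
\emptyset\ne\Sigma\ne\RR^n,\qquad \Sigma+\Gamma_n\subset\Sigma .
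\]
An \emph{elliptic cone} is an elliptic set invariant under multiplication by positive numbers. We study the equation
\begin{equation}\label{eq}
\lambda(A_{g_u})\in\partial\Sigma,\qquad u>0 .
\end{equation}
In view of the classification of Li and Li \cite{LL}, this is the general form of a conformally invariant degenerate elliptic equation on $\RR^n$. The Yamabe type equation $f(\lambda(A_{g_u}))=1$ corresponds to $\Sigma=\{f>1\}$.

\begin{Def}[\cite{Li,LNW}]
A positive continuous function $u$ (or the corresponding $\psi$) is a viscosity solution of \eqref{eq} if, whenever $\varphi\in C^2$ touches $\psi$ from above (respectively below) at a point, the vector of eigenvalues of $e^{2\varphi}g^{-1}A[\varphi]$ at that point lies in $\overline\Sigma$ (respectively $\RR^n\setminus\Sigma$).
\end{Def}

Li, Nguyen and Wang \cite[Theorem 1.1]{LNW} proved that viscosity solutions are locally Lipschitz when $M$ is a Euclidean domain and $\Sigma$ is a convex cone. Gonz\'alez, Li and Nguyen \cite{GLN} proved the same for Yamabe type equations of negative type on Euclidean domains. The method is to compare a solution with its Kelvin transforms. It needs a conformally flat background, and it needs a comparison principle, which already fails for the positive Yamabe equation. On general manifolds there are local gradient estimates for \emph{smooth} solutions; see \cite{Chen,GW,Li} and, for non-convex cones, Chu, Li and Li \cite{CLL}.

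To state our main result, let $\one=(1,\dots,1)$ and
\[
G(\lambda)=\sup\{t:\lambda-t\one\in\Sigma\}.
\]
The function $G$ is Lipschitz and non-decreasing in each variable, and $G(\lambda+t\one)=G(\lambda)+t$. Moreover $\Sigma=\{G>0\}$ and $\partial\Sigma=\{G=0\}$. Let $\partial^*\Sigma$ be the set of points of $\partial\Sigma$ where $G$ is differentiable. There the partial derivatives $G_i$ are non-negative and add up to $1$. Put $N(\lambda)=(1+\sum G_i\lambda_i^2)^{1/2}$ and
\[
\omega(t)=\sup\Big\{\frac{(\sum G_i\lambda_i)^+}{N(\lambda)}:\ \lambda\in\partial^*\Sigma,\ N(\lambda)\ge t\Big\},\qquad\sup\emptyset:=0 .
\]
For every elliptic set, $\omega$ is non-increasing, and $0\le\omega\le1$ by the Cauchy--Schwarz inequality.

\begin{thm}[Local Lipschitz regularity]\label{thm:main}
Let $(M,g)$ be a smooth Riemannian manifold of dimension $n\ge3$ and let $\Sigma$ be an elliptic set. Assume any one of the following:
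\begin{enumerate}[(a)]
\item $\Sigma$ is a cone;
\item $\Sigma$ or $\RR^n\setminus\Sigma$ is convex;
\item $\Sigma$ is semialgebraic;
\item $n=3$; or $n=4$ and $\Sigma\subset\Gamma_1$;
\item $\int_1^\infty\omega(t)^2\,\frac{dt}t<\infty$.
\end{enumerate}
Then every continuous viscosity solution of \eqref{eq} belongs to $C^{0,1}_{loc}(M)$.
\end{thm}

For example, consider the equation $f(\lambda(A_{g_u}))=1$. In dimensions $3$ and $4$, case (d) applies to all the pairs $(f,\Gamma)$ introduced in \cite{LNW} and \cite{LNW2}. In every dimension, case (e) applies when $f$ is $C^1$ and homogeneous of degree one and $\sum f_{\lambda_i}$ has a positive lower bound, because then $\sum G_i\lambda_i=1/\sum f_{\lambda_i}$. Concavity of $f$ is not required.

Our second result makes the theorem of \cite{LNW} quantitative. For an elliptic cone $\Gamma$ set
\[
\mu=\inf\{c:(c,-1,\dots,-1)\in\Gamma\}\in[0,\infty],\qquad \kappa=\frac{\mu+1}{|\mu-1|},
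\]
with $\kappa=1$ if $\mu=\infty$. Let $g_H$ be the Poincar\'e metric of curvature $-1$ on the unit ball $B\subset\RR^n$, and $d$ its distance.

\begin{thm}[Gradient estimate and Harnack inequality]\label{thm:est}
Let $\Gamma$ be an elliptic cone with $\mu\ne1$, and let $u$ be a continuous viscosity solution of $\lambda(A^u)\in\partial\Gamma$ in $B$. Write $u^{\frac4{n-2}}|dx|^2=e^{-2\psi}g_H$. Then
\begin{equation}\label{SP}
|\psi(x)-\psi(y)|\le\kappa\,\min\{2d(x,y),\ d(x,y)+4\}\qquad\text{for all }x,y\in B .
\end{equation}
If $\mu=\infty$, the factor $2$ can be replaced by $\sqrt2$. For every such $\Gamma$ there is a solution with $|\psi(x)-\psi(y)|=\kappa\,d(x,y)$ along an entire geodesic.
\end{thm}

Evaluating at the centre of a ball, we find that solutions on a domain $\Omega\subset\RR^n$ satisfy
\[
|\nabla\ln u|\le\frac{2(n-2)\kappa}{\operatorname{dist}(\cdot,\partial\Omega)}\quad\text{a.e.},
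\]
and that no constant below $(n-2)\kappa$ is possible. The cones of \cite{LNW} lie in $\Gamma_1$, so $\mu\ge n-1$ and the constant is at most $2n$. This is twice the sharp constant for positive harmonic functions. For the G\aa rding cones $\Gamma_k$ with $k\ge2$ we have $\mu=\infty$, and the best constant lies between $n-2$ and $\sqrt2\,(n-2)$.

Estimates of this kind with unspecified constants were proved in \cite{Li,LN14,CLL}. The condition $\mu\ne1$ was identified in \cite{CLL}, whose Liouville theorem is the case $\Omega=\RR^n$. The condition is necessary: when $\mu=1$, every function $u=e^{cx_1}$ is a solution.

Our third result shows that the conclusion of Theorem \ref{thm:main} is optimal, even for cones on Euclidean domains.

\begin{thm}[Optimality of Lipschitz regularity]\label{thm:ex}
Let $n\ge9$. There exist an elliptic cone $\Gamma$, a ball $\Omega\subset\RR^n$, and real analytic functions $\psi_0,\rho$ on $\Omega$ with $\nabla\rho\ne0$, with the following property. For every $f:\RR\to\RR$ with Lipschitz constant at most $1$, the function
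\[
\psi=\psi_0+f(\rho)
\]
is a viscosity solution of $\lambda(A[\psi])\in\partial\Gamma$ in $\Omega$. If $f$ is also convex, then $\psi$ is a viscosity solution of $\lambda(A[\psi])\in\partial(\Gamma\cap\Gamma_1)$ as well.
\end{thm}

Here $f'$ is an arbitrary measurable function bounded by $1$. So the gradient of a solution may be nowhere continuous, and may lie in no Sobolev space of positive order. The cone $\Gamma\cap\Gamma_1$ satisfies all the assumptions of \cite[Theorem 1.1]{LNW} except convexity, and it admits solutions that are non-differentiable on a dense set. Earlier singular examples include the $C^{1,\epsilon}$ solutions of Nadirashvili and Vl\u adu\c t \cite{NV} and, for equations of negative type, the solutions of Li and Nguyen \cite{LN21} whose gradient jumps across a sphere.

The proof of Theorem \ref{thm:main} doubles the variables. It combines Barles' weak Bernstein method \cite{B91,B17} with a concave test function as in Ishii and Lions \cite{IL}. We also use a path of resolvents, an idea which \cite{B17} attributes to Cardaliaguet. For cones, the weak Bernstein method and a change of unknown are all that is needed. For other sets, the factor $e^{2\psi}$ produces an unbounded zeroth order term, possibly of the wrong sign, which these methods do not allow. We control this term in two ways. One is to select the scale at which the variables are doubled. The other is to observe that concavity of the test function shifts the ordered eigenvalues by one place.

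We have not been able to remove the assumptions on $\Sigma$ in all dimensions.

\begin{question}
For $n\ge4$, does Theorem \ref{thm:main} hold for every elliptic set?
\end{question}

Section \ref{sec:pre} contains preliminaries. Theorem \ref{thm:main} is proved in Section \ref{sec:lip}, together with a version for operators that are not conformally invariant. Theorems \ref{thm:est} and \ref{thm:ex} are proved in Sections \ref{sec:est} and \ref{sec:ex}.

\section{Preliminaries}\label{sec:pre}

Eigenvalues are listed in increasing order unless stated otherwise. For a symmetric matrix $X$ we write $X(\xi)=\xi^TX\xi$. Every elliptic set satisfies $\overline\Sigma+\Gamma_n\subset\Sigma$ and $\Sigma+\overline\Gamma_n\subset\Sigma$.

We use the theorem on sums \cite[Theorem 3.2]{CIL} in the following form. Let $v$ be continuous, let $\Theta$ be $C^2$, and suppose that $v(x')-v(y')-\Theta(x',y')$ has a local maximum at $(x,y)$. Then for every $\varepsilon>0$ there are $(\nabla_x\Theta,X)\in\overline J^{2,+}v(x)$ and $(-\nabla_y\Theta,Y)\in\overline J^{2,-}v(y)$ such that
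\begin{equation}\label{sums}
X(\xi)-Y(\zeta)\le\nabla^2\Theta\big((\xi,\zeta)\big)+\varepsilon(|\xi|^2+|\zeta|^2)\qquad\text{for all }\xi,\zeta\in\RR^n .
\end{equation}
Since $\overline\Sigma$ and $\RR^n\setminus\Sigma$ are closed, the viscosity conditions extend to these closed semijets.

\begin{lem}\label{lem:dini}
If an elliptic set $\Sigma$ is a cone, or is convex, or is semialgebraic, then it satisfies condition (e).
\end{lem}

\begin{proof}
If $\Sigma$ is a cone, then $G$ is homogeneous and $\sum G_i\lambda_i=0$ on $\partial^*\Sigma$. If $\Sigma$ is convex, then $G$ is concave and $\sum G_i\lambda_i\le-G(0)$ on $\partial^*\Sigma$, so $\omega(t)\le|G(0)|/t$.

Let $\Sigma$ be semialgebraic. By the Tarski--Seidenberg theorem, so are $G$, $\partial^*\Sigma$, $G_i$, $N$ and $\omega$. We use two standard facts \cite{BCR,vdD}. First, a semialgebraic family of non-empty sets has a semialgebraic selection. Second, a semialgebraic function $h$ of one variable either vanishes for large $t$, or is $C^1$ for large $t$ with $h\sim ct^\gamma$ and $th'/h\to\gamma$ for some $c\neq0$ and $\gamma\in\mathbb Q$. By the second fact it suffices to show that $\omega(t)\to0$.

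Suppose not. Then there are $c>0$ and a semialgebraic curve $\lambda(t)\in\partial^*\Sigma$ along which $N\ge t$ and $\sum G_i\lambda_i\ge cN$. Let $\gamma\ge1$ be the exponent of $N(\lambda(t))$, and $\gamma_i$ that of $\lambda_i(t)$; put $\gamma_i=\gamma$ if $\lambda_i$ vanishes for large $t$. We have
\[
G_i|\lambda_i|\le\min\{|\lambda_i|,N^2/|\lambda_i|\}.
\]
This is at most $N$, and it is $o(N)$ if $\gamma_i\ne\gamma$. Therefore
\[
0=t\frac d{dt}G(\lambda(t))=\sum(\gamma_i+o(1))G_i\lambda_i=\gamma\sum G_i\lambda_i+o(N),
\]
a contradiction.
\end{proof}

\begin{lem}\label{lem:flow}
Let $\Sigma$ be an elliptic set, $t\ge1$ and $\sigma>0$. Suppose that $\lambda\in C^1([0,1];\RR^n)$ satisfies $\lambda(0)\in\overline\Sigma$ and
\[
\dot\lambda_i\ge\sigma V_i(\lambda),\qquad V_i(\lambda):=2t^2-\lambda_i+\frac{\omega(t)^2}{t^2}\lambda_i^2,\qquad i=1,\dots,n .
\]
Then $\lambda(1)\in\Sigma$.
\end{lem}

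\begin{proof}
Consider a point of $\partial^*\Sigma$. If $N\le t$, then $\sum G_i\lambda_i\le N\le t^2$. If $N\ge t$, then
\[
\sum G_i\lambda_i\le\omega(t)N\le\frac{t^2}2+\frac{\omega(t)^2}{2t^2}N^2\le t^2+\frac{\omega(t)^2}{t^2}\sum G_i\lambda_i^2 .
\]
Hence $\nabla G\cdot V\ge1$ on $\partial^*\Sigma$.

Now let $G(\lambda(s))=0$. If $G$ is differentiable at $z$, then it has the same gradient at $z-G(z)\one\in\partial^*\Sigma$. By the continuity of $V$, we get $\nabla G(z)\cdot\dot\lambda(s)\ge\sigma/2$ for almost every $z$ near $\lambda(s)$. As $G$ is Lipschitz, it follows that
\[
\liminf_{s'\to s}\frac{G(\lambda(s'))}{s'-s}\ge\frac\sigma2 .
\]
So $G\circ\lambda$ is positive just after, and negative just before, each of its zeros. Since $G(\lambda(0))\ge0$, it is positive on $(0,1]$.
\end{proof}

\section{Lipschitz regularity of viscosity solutions}\label{sec:lip}

\subsection{Jets of a function that is not Lipschitz}

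We work near $0\in\RR^n$ with operators of the form
\[
F(x,s,q,X)=P(x)^T\big(X+L(x,s,q)\big)P(x).
\]
Here $P$ is a Lipschitz field of invertible matrices, and $L$ is a $C^1$ function with values in the symmetric matrices. We assume that, for $(x,s)$ near $(0,0)$ and all large $|q|$,
\begin{equation}\label{L}
|L|+|\nabla_xL|+|q||\nabla_qL|\le C_0|q|^2,\qquad \partial_sL\le-\frac{|q|^2}{C_0}I .
\end{equation}

\begin{prop}\label{prop:jets}
There is a constant $C\geq1$, depending only on $P$ and $L$, with the following property. Let $v$ be continuous, with $v(0)=0$, and not Lipschitz in any neighbourhood of $0$. Let $K\ge C$. Then for every large $\ell$ there are points $x,y$, jets $(q_x,X)\in\overline J^{2,+}v(x)$ and $(q_y,Y)\in\overline J^{2,-}v(y)$, and numbers $p\ge\ell^2/3$ and $\theta=\theta(\ell)\in(0,1)$, such that
\[
|x|,|y|,|v(x)|,|v(y)|\le\frac1K,\qquad 0<\delta:=v(x)-v(y)\le\frac1K,
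\]
and the matrices $A=F(x,v(x),q_x,X)$ and $B=F(y,v(y),q_y,Y)$ satisfy the following.
\begin{enumerate}[(i)]
\item For all $\xi,\zeta\in\RR^n$,
\[
A(\xi)-B(\zeta)\le\frac{Cp^2}{\theta\delta}|\xi-\zeta|^2-\frac{\delta p^2}C|\zeta|^2 .
\]
\item Let $a_i,b_i$ be the eigenvalues of $A,B$, and put $a_{n+1}=+\infty$. Then $a_1\le-\frac{Kp^2}{C\theta}$ and, for $1\le i\le n$,
\[
a_{i+1}\ge\frac{Cp^2}K\quad\Longrightarrow\quad b_i\ge\frac1C\min\Big\{a_{i+1},\frac{Kp^2}\theta\Big\}.
\]
\end{enumerate}
Moreover,
\begin{equation}\label{div}
\int^\infty\frac{\theta(\ell)}{1-\theta(\ell)}\,\frac{d\ell}\ell=\infty .
\end{equation}
\end{prop}

\begin{proof}
Constants denoted by $C$ do not depend on $v$, $K$ or $\ell$.

\medskip\noindent\emph{Step 1: the points.}
Choose $R\le\frac1{2K}$ such that the oscillation of $v$ on $\overline B_{2R}$ is at most $1/K$. Put $\eta(x)=R^2-|x|^2$ and $k(t)=(e^{Kt}-1)/K$. Note that $\eta\le1$ and $|\nabla\eta|\le1$ on $B_R$. Define
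\[
m(\ell)=\max_{\overline B_R\times\overline B_{2R}}\Big\{\big(\eta(x)\,k(v(x)-v(y))^+\big)^{1/2}-\ell|x-y|^{1/2}\Big\}.
\]
If $m(\ell)\le0$ for some $\ell$, then $v$ is Lipschitz in $B_{R/2}$. Hence $m>0$. Let $(x,y)$ be a maximum point and $r=|x-y|$. Then $\eta(x)>0$, $\delta>0$ and $0<r\le2/\ell^2$. So $(x,y)$ is an interior point for large $\ell$, and $m(\ell)\to0$ by the uniform continuity of $v$. Set
\[
\theta=\frac{\ell\sqrt r}{m+\ell\sqrt r}.
\]
The function $m$ is a maximum of affine functions of $\ell$. It is therefore convex, and $m'=-\sqrt r$ wherever it is differentiable. Thus $\theta/(1-\theta)=-\ell m'/m$ almost everywhere, which gives \eqref{div}.

\medskip\noindent\emph{Step 2: the jets.}
Let $\phi(t)=(m+\ell\sqrt t)^2$. Then
\[
r\phi'(r)=\theta\phi(r),\qquad\phi'(r)\ge\ell^2,\qquad r\phi''(r)=-\tfrac12(1-\theta)\phi'(r).
\]
Near $(x,y)$ we have
\[
v(x')-v(y')\le\Theta(x',y'):=\frac1K\ln\Big(1+\frac{K\phi(|x'-y'|)}{\eta(x')}\Big),
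\]
with equality at $(x,y)$. From now on $\eta$ and $\nabla\eta$ are evaluated at $x$. Put
\[
\ee=\frac{x-y}r,\qquad p=e^{-K\delta}\frac{\phi'(r)}\eta,\qquad\delta'=e^{-K\delta}\frac{\phi(r)}\eta=\frac{1-e^{-K\delta}}K .
\]
Since $K\delta\le1$,
\begin{equation}\label{sizes}
\frac\delta2\le\delta'\le\delta,\qquad pr=\theta\delta',\qquad 1\le\frac1\eta\le\frac{3p}{\ell^2}.
\end{equation}
The first derivatives are $q_x=\nabla_x\Theta=p\ee-\delta'\nabla\eta/\eta$ and $q_y=-\nabla_y\Theta=p\ee$. Write $z=\xi-\zeta=z_1\ee+z^\perp$ with $z^\perp\perp\ee$. Then
\begin{align*}
\nabla^2\Theta\big((\xi,\zeta)\big)
&=\frac pr\Big(|z^\perp|^2-\frac{1-\theta}2z_1^2\Big)-\frac{2p}\eta z_1\nabla\eta\cdot\xi\\
&\quad+2\delta'\Big(\frac{(\nabla\eta\cdot\xi)^2}{\eta^2}+\frac{|\xi|^2}\eta\Big)-K\Big(pz_1-\frac{\delta'}\eta\nabla\eta\cdot\xi\Big)^2 .
\end{align*}
The last term is at most $-\frac K2p^2z_1^2+\delta\eta^{-2}|\xi|^2$. By \eqref{sizes}, $\frac{Kp^2}\theta\le\frac pr\le\frac{2p^2}{\theta\delta}$. Therefore
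\[
\nabla^2\Theta\big((\xi,\zeta)\big)\le p^2\Big\{\frac2{\theta\delta}|z^\perp|^2-\frac K{2\theta}z_1^2+C|z||\xi|+\frac{C\delta}{\ell^4}|\xi|^2\Big\}.
\]
Take $X,Y$ from \eqref{sums} with $\varepsilon=\delta p^2/\ell^4$. Let $L_x=L(x,v(x),q_x)$ and $L_y=L(y,v(y),q_y)$. We have $r\le\delta/p$ and $|q_x-q_y|\le3\delta p/\ell^2$. So for large $\ell$, \eqref{L} gives $L_x-L_y\le-\frac{\delta p^2}{2C_0}I$. Also $|L_x(\xi)-L_x(\zeta)|\le Cp^2|z|(|z|+|\zeta|)$. It follows that, for large $\ell$, the matrices $\tilde X=X+L_x$ and $\tilde Y=Y+L_y$ satisfy
\begin{equation}\label{key}
\tilde X(\xi)-\tilde Y(\zeta)\le p^2\Big\{\frac2{\theta\delta}|z^\perp|^2-\frac K{2\theta}z_1^2+C|z|(|z|+|\zeta|)-\frac\delta C|\zeta|^2\Big\}.
\end{equation}

\medskip\noindent\emph{Step 3: proof of (i).}
By Young's inequality, the right side of \eqref{key} is at most $p^2\{\frac C{\theta\delta}|z|^2-\frac\delta C|\zeta|^2\}$. Replace $\xi,\zeta$ by $P(x)\xi,P(y)\zeta$. We have
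\[
|P(x)\xi-P(y)\zeta|^2\le C|\xi-\zeta|^2+Cr^2|\zeta|^2,\qquad\frac{r^2}{\theta\delta}\le\frac\delta{p^2}.
\]
So (i) holds for large $\ell$.

\medskip\noindent\emph{Step 4: proof of (ii).}
Take $\zeta=\xi+s\ee$ in \eqref{key}. For $K\ge C$ we obtain
\begin{equation}\label{shift}
\tilde Y(\xi+s\ee)\ge\tilde X(\xi)+\frac{Kp^2}{4\theta}s^2-\frac{C'p^2}K|\xi|^2 ,
\end{equation}
where $C'$ depends only on $L$. The choice $\xi=\ee$, $s=-1$ gives $\tilde X(\ee)\le-\frac{Kp^2}{8\theta}$, and hence the bound on $a_1$.

Next suppose that $\tilde X(\xi)\ge T|\xi|^2$ on a subspace $E$ of dimension $n-i$, where $\frac{2C'p^2}K\le T\le\frac{Kp^2}{2\theta}$. By \eqref{shift},
\[
\tilde Y(\xi+s\ee)\ge\frac T2(|\xi|^2+s^2)\ge\frac T4|\xi+s\ee|^2\qquad\text{for }\xi\in E,\ s\in\RR .
\]
The first inequality shows that $\ee\notin E$. So $\tilde Y\ge\frac T4I$ on a subspace of dimension $n-i+1$. As $P$ and $P^{-1}$ are bounded, (ii) follows from the min-max principle.
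\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

Suppose that $\psi$ is not Lipschitz in any neighbourhood of some point, and choose coordinates centred there. Near $0$ write
\[
\psi=h(v),\qquad h(s)=\psi(0)+s+\frac{s^2}2-\frac{s^3}6,\qquad v(0)=0 .
\]
Equation \eqref{eq} says that the vector of eigenvalues of $\Lambda(v)F(x,v,\partial v,\partial^2v)$ lies in $\partial\Sigma$, in the viscosity sense. Here $\Lambda=e^{2h}h'$, $P=(g_{ij})^{-1/2}$, and, with $\Gamma_{ij}^k$ the Christoffel symbols,
\[
L_{ij}=\Big(\frac{h''}{h'}+h'\Big)q_iq_j-\frac{h'}2|q|_g^2\,g_{ij}-\Gamma_{ij}^kq_k+\frac{(A_g)_{ij}}{h'} .
\]
At $s=0$ we have $(h''/h'+h')'=-1$, $h''=1$ and $(\ln\Lambda)'=3$. In particular \eqref{L} holds.

We apply Proposition \ref{prop:jets}, taking first $K$ and then $\ell$ large. Constants may now depend on $g$ and $\psi(0)$, but not on $K$ or $\ell$. Put $\hat A=\Lambda(v(x))A$ and $\hat B=\Lambda(v(y))B$. From now on $a,b\in\RR^n$ denote the eigenvalues of $\hat A,\hat B$. They still satisfy (ii), with a larger $C$, and
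\begin{equation}\label{inout}
a\in\overline\Sigma,\qquad b\notin\Sigma .
\end{equation}
Let $\sigma=\ln\Lambda(v(x))-\ln\Lambda(v(y))$, so that $2\delta\le\sigma\le4\delta\le1$. By (i) there is a constant $C_1\ge2$ such that
\[
\hat A(\xi)-e^\sigma\hat B(\zeta)\le\frac1{2\epsilon}|\xi-\zeta|^2-e^\sigma\nu|\zeta|^2,\qquad\epsilon:=\frac{\theta\sigma}{C_1p^2},\quad\nu:=\frac{\sigma p^2}{C_1}.
\]
Taking $\zeta=0$ gives $\epsilon\hat A\le\frac12I$. Now increase $\frac1{2\epsilon}$ to $\frac1\epsilon$ and take $\xi=(I-\epsilon\hat A)^{-1}\zeta$. This gives $\hat B\ge e^{-\sigma}\hat A(I-\epsilon\hat A)^{-1}+\nu I$, and therefore
\begin{equation}\label{res}
b_i\ge\frac{e^{-\sigma}a_i}{1-\epsilon a_i}+\nu,\qquad i=1,\dots,n .
\end{equation}
Since $e^{-\sigma}/(1-\epsilon a_i)\ge e^{\epsilon a_i-\sigma}\ge1+\epsilon a_i-\sigma$, we have in particular
\begin{equation}\label{gain}
b_i>a_i\ \text{ if }a_i\le0,\qquad b_i-a_i\ge\nu-\sigma a_i+\epsilon a_i^2\ \text{ if }a_i>0 .
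\end{equation}
By Lemma \ref{lem:dini}, there are three cases to consider.

\medskip\noindent\emph{Case 1: condition (e) holds.}
Then $\omega(\ell)\to0$. By \eqref{div}, there are arbitrarily large $\ell$ with $\theta(\ell)\ge8C_1^2\,\omega(\ell)^2$. Fix one so large that $t:=p/(2\sqrt{C_1})\ge\ell\ge1$. For $0\le s\le1$ set
\[
z_i(s)=\frac{e^{-\sigma s}a_i}{1-s\epsilon a_i},\qquad\lambda_i(s)=z_i(s)+s\nu .
\]
We have $z_i\le\lambda_i$, $z_i^2\ge\frac12\lambda_i^2-\nu^2$ and $\epsilon\nu\le\frac12$. Hence
\[
\dot\lambda_i=\nu-\sigma z_i+\epsilon e^{\sigma s}z_i^2\ge\frac\nu2-\sigma\lambda_i+\frac\epsilon2\lambda_i^2=\sigma\Big(2t^2-\lambda_i+\frac\theta{8C_1^2t^2}\lambda_i^2\Big).
\]
Since $\omega(t)\le\omega(\ell)$, Lemma \ref{lem:flow} gives $\lambda(1)\in\Sigma$. By \eqref{res}, $b\in\Sigma$, contradicting \eqref{inout}.

\medskip\noindent\emph{Case 2: condition (d) holds.}
By \eqref{inout}, there is an index $i$ with $b_i\le a_i$. By \eqref{gain},
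\[
\frac{p^2}{C_1}=\frac\nu\sigma\le a_i\le\frac\sigma\epsilon=\frac{C_1p^2}\theta .
\]
For large $K$, property (ii) excludes each value of $i$:
\begin{itemize}
\item $i\ne1$, because $a_1<0$.
\item If $i=2$, then $b_1\ge p^2/C$. So $b\in\Sigma$ for large $\ell$, contradicting \eqref{inout}.
\item If $i=n$, then $b_n\ge\frac{Kp^2}{C\theta}>a_n$, contradicting the choice of $i$.
\item If $n=4$, $\Sigma\subset\Gamma_1$ and $i=3$, then $a_4\ge-a_1/3\ge\frac{Kp^2}{C\theta}$. Hence $b_3\ge\frac{Kp^2}{C\theta}>a_3$, again a contradiction.
\end{itemize}

\noindent\emph{Case 3: $\RR^n\setminus\Sigma$ is convex.}
Let $S=\sigma/\epsilon=C_1p^2/\theta$. By \eqref{gain}, $b_i-a_i\ge-\sigma S/4$ for all $i$. By (ii), $b_n\ge2nS$ for large $K$. It follows that $b_n-a_n\ge n\sigma S$: this is immediate if $a_n\le nS$, and otherwise it follows from \eqref{gain}.

The point $a$ is not interior to the convex set $\RR^n\setminus\Sigma$. So there is a vector $c\ne0$ with $c\cdot a\ge c\cdot\lambda$ for all $\lambda\notin\Sigma$. Ellipticity gives $c_i\ge0$. By the symmetry of $\Sigma$ and the rearrangement inequality, we may assume that $c_1\le\dots\le c_n$. Then
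\[
0\ge c\cdot(b-a)\ge c_n\sigma S\Big(n-\frac{n-1}4\Big)>0 .
\]
This contradiction completes the proof.\hfill$\Box$

\subsection{Operators without conformal invariance}

Proposition \ref{prop:jets} also determines which of the quadratic operators studied in \cite{LNW} have local Lipschitz regularity for all cones.

\begin{cor}
Let $n\ge2$, let $\alpha,\beta\in\RR$ with $\beta\ne0$, and let $U$ be a non-empty open cone of symmetric matrices which is stable under addition of positive definite matrices. Then every continuous viscosity solution of
\[
\nabla^2\psi+\alpha\,\nabla\psi\otimes\nabla\psi-\beta|\nabla\psi|^2I\in\partial U
\]
on a Euclidean domain is locally Lipschitz. For $\beta=0$ this fails for every $\alpha$.
\end{cor}

\begin{proof}
If $\beta<0$, replace $\psi$ by $-\psi$ and $U$ by the complement of $-\overline U$. So we may assume $\beta>0$. Write $\psi=h(v)$ with $h(s)=\psi(0)+s+s^2/2-\alpha s^3/6$. Then $v$ solves $\nabla^2v+L\in\partial U$, where $L=(h''/h'+\alpha h')\,q\otimes q-\beta h'|q|^2I$ satisfies \eqref{L}. If $v$ were not Lipschitz near $0$, then (i) with $\xi=\zeta$ would give $A<B$ with $A\in\overline U$ and $B\notin U$, which is impossible.

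For $\beta=0$ take $U=\{X:X_{11}>0\}$, as in \cite{LNW}. Every continuous function of $x_2$ is then a solution.
\end{proof}

\section{Gradient estimate and Harnack inequality}\label{sec:est}

In this section we prove Theorem \ref{thm:est}. Replacing $u(x)$ by $u(\tau x)$ and letting $\tau\uparrow1$ at the end, we may assume that $u$ is positive and continuous on $\overline B$. Then $\psi=\ln w-\ln w_H$, where $w=u^{-2/(n-2)}$ and $w_H=(1-|x|^2)/2$. The function $\ln w$ is continuous on $\overline B$, and $\ln w_H$ is $1$-Lipschitz for $g_H$. Hence
\[
m(s):=\sup\{\psi(x)-\psi(y):d(x,y)=s\}
\]
is finite. Throughout this section $r=\tanh(s/2)$, so that $dr/ds=(1-r^2)/2$.

Fix a number $c$ strictly between $1$ and $\mu$, and let $\kappa_c=\frac{c+1}{|c-1|}>1$. If $\mu<c<1$, then $(c,-1,\dots,-1)\in\Gamma$. If $1<c<\mu$, then $(c,-1,\dots,-1)\notin\overline\Gamma$. Indeed, for $c<c'<\mu$, a multiple of this vector by a factor slightly above $1$ is smaller in every entry than $(c',-1,\dots,-1)\notin\Gamma$. Put
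\[
W(r)=|r^{1-c}-1|^{\frac2{1-c}},\qquad\beta(r)=\frac1{1-r^{c-1}},\qquad\chi(s)=\operatorname{sgn}(c-1)\ln\frac{2W(r)}{1-r^2}.
\]
The functions $W(|x|)$ are among the radial solutions of \cite{LN14}. Since $rW'/W=2\beta$, we have
\begin{equation}\label{chi}
\chi'=\operatorname{sgn}(c-1)\Big(r+\frac{1-r^2}r\beta\Big),\qquad(\chi')^2=1+(Q(r)-1)(1-r^2),
\end{equation}
where $Q(r)=2\beta+(r^{-2}-1)\beta^2$.

\begin{lem}\label{lem:bar}
The function $m-\chi$ is non-increasing on $(0,\infty)$.
\end{lem}

\begin{proof}
We have $r\beta'=(c-1)\beta(\beta-1)$ and $\beta(\beta-1)>0$. So, for the Euclidean background, $A[\ln W(|x|)]$ has the eigenvalues $2r^{-2}\beta(\beta-1)\,(c,-1,\dots,-1)$ at $|x|=r$.

Let $c>1$. By the definition of a viscosity solution, $\ln w-\ln W$ has no local maximum in $0<|x|<1$. It tends to $-\infty$ at $\partial B$. So its maximum over $|x|=r$ is non-increasing in $r$. By M\"obius invariance, $\max_{d(\cdot,y)=s}\psi-\chi(s)$ is non-increasing in $s$ for every $y\in B$.

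If $c<1$, then $\ln w-\ln W$ has no local minimum and tends to $+\infty$ at $\partial B$. In the same way, $\min_{d(x,\cdot)=s}\psi+\chi(s)$ is non-decreasing in $s$ for every $x\in B$. In both cases the lemma follows by taking a supremum over the centres.
\end{proof}

The next lemma is a two-point argument with reflected variations, as in \cite{AC}. Because $\Gamma$ is a cone, we may give the two points different weights.

\begin{lem}\label{lem:two}
If $\Lambda>1$ and $\Lambda^2>Q(r_0)$ for some $r_0\in(0,1)$, then $m(s)\le\Lambda s$ for all $s$.
\end{lem}

\begin{proof}
Let $r_0=\tanh(s_0/2)$. For $\varepsilon>0$ define $\phi$ by
\[
\phi(0)=0,\qquad\phi'=\big(1+(\Lambda^2-1)(1-r^2)^{1+\varepsilon}\big)^{1/2}\in(1,\Lambda].
\]
By \eqref{chi}, for small $\varepsilon$ we have $\phi'>\chi'$ on an interval $[s_0,s_1]$ with $s_1>s_0$. It suffices to prove that $m\le\phi$ on $[0,s_1]$, since longer geodesics can be subdivided.

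Suppose that $\sup_{[0,s_1]}(m-\phi)>0$. By Lemma \ref{lem:bar}, this supremum equals the supremum over $[0,s_0]$. If pairs with $d(x,y)\le s_0$ approach $\partial B$, then $|x-y|\to0$, and so $\psi(x)-\psi(y)\le d(x,y)+o(1)\le\phi(d(x,y))+o(1)$. Hence the supremum is attained. Thus $\psi(x)-\psi(y)-\phi(d(x,y))$ has a local maximum at a pair with $0<s=d(x,y)\le s_0$.

Apply \eqref{sums} in normal coordinates at $x$ and at $y$. Identify the two tangent spaces by parallel transport, let $\ee$ be the direction of the geodesic from $y$ to $x$, and let $p=\phi'(s)$. By the second variation formula in hyperbolic space,
\[
X(\xi)-Y(\zeta)\le\phi''(s)(\xi_1-\zeta_1)^2+p\,\frac{(|\xi^\perp|^2+|\zeta^\perp|^2)\cosh s-2\xi^\perp\cdot\zeta^\perp}{\sinh s},
\]
up to an error $\varepsilon'(|\xi|^2+|\zeta|^2)$ with $\varepsilon'>0$ as small as we wish. Since $A_{g_H}=-\frac12g_H$, the matrices
\[
A=X+p^2\ee\otimes\ee-\tfrac12(p^2+1)I,\qquad B=Y+p^2\ee\otimes\ee-\tfrac12(p^2+1)I
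\]
satisfy $\lambda(A)\in\overline\Gamma$ and $\lambda(B)\notin\Gamma$.

Let $O=I-2\ee\otimes\ee$ and $0<z<1$. Insert the vectors $(1+z)\xi$ and $(1-z)O\xi$, and use $2p\phi''=-(1+\varepsilon)r(p^2-1)$. We obtain
\begin{multline*}
(1+z)^2A(\xi)-(1-z)^2B(O\xi)\le2(p^2-1)\Big(z-\frac{(1+\varepsilon)r}p\Big)\xi_1^2\\
+\frac{2p}r(z-pr)\Big(z-\frac rp\Big)|\xi^\perp|^2+4\varepsilon'|\xi|^2 .
\end{multline*}
For $z$ slightly larger than $r/p$ and $\varepsilon'$ small, the right side is negative definite. As $\Gamma$ is an elliptic cone, $\lambda(B)\in\Gamma$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:est}]
From $e^t-1\ge t$ we get
\begin{equation}\label{beta}
0<\beta\le1+\frac1{(c-1)\ln\frac1r}\quad(c>1),\qquad 0<-\beta\le\frac1{(1-c)\ln\frac1r}\quad(c<1).
\end{equation}
Take $r_0=e^{-1/2}$. If $c>1$, then $\beta(r_0)\le\kappa_c$ and $Q(r_0)\le(e+1)\kappa_c^2$. If $c<1$, then $|\beta(r_0)|\le\kappa_c+1$ and $Q(r_0)\le2|\beta|(|\beta|-1)\le2\kappa_c(\kappa_c+1)$. In both cases $Q(r_0)<4\kappa_c^2$, and Lemma \ref{lem:two} gives $m(s)\le2\kappa_cs$.

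Next use \eqref{chi}, \eqref{beta} and $1-r^2\le2\ln\frac1r$. They give $\chi'\le\kappa_c/r$ if $c>1$, and $\chi'\le(\kappa_c+1)/r-r$ if $c<1$. In both cases $\chi'\le\kappa_c+3\kappa_c(r^{-1}-1)$. Moreover,
\[
s_0=\ln\frac{1+r_0}{1-r_0}<\frac32,\qquad\int_{s_0}^\infty(r^{-1}-1)\,ds=2\ln\frac{1+r_0}{2r_0}<\frac23 .
\]
By Lemma \ref{lem:bar}, $m(s)\le2\kappa_cs_0+\chi(s)-\chi(s_0)\le\kappa_c(s+4)$ for $s\ge s_0$. For $s\le s_0$ this bound is weaker than the previous one. Letting $c\to\mu$ proves \eqref{SP}.

If $\mu=\infty$, then $Q(r_0)\to1+r_0^{-2}$ as $c\to\infty$, for each $r_0$. Letting $r_0\to1$, Lemma \ref{lem:two} gives $m(s)\le\sqrt2\,s$.

For the last assertion, pass to the half-space $\{x_n>0\}$, where $w_H=x_n$. If $\mu<\infty$, take $w=x_n^{2/(1-\mu)}$. Its Schouten eigenvalues are a positive multiple of $(\mu,-1,\dots,-1)\in\partial\Gamma$. If $\mu=\infty$, take $w=1$. In both cases $\psi=\pm\kappa\ln x_n$, so $|\psi(x)-\psi(y)|=\kappa\,d(x,y)$ on vertical lines.
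\end{proof}

\section{Counterexamples to higher regularity}\label{sec:ex}

We use functions of the eigenvalues of a Hermitian matrix, and build the equation from the solutions. Both devices are familiar from the work of Nadirashvili, Tkachev and Vl\u adu\c t \cite{NTV}. What makes the profile $f$ arbitrary here is that a double eigenvalue of the restriction of $A[\psi]$ to a hyperplane is an eigenvalue of $A[\psi]$ with a fixed index, whatever the remaining entries are.

\begin{proof}[Proof of Theorem \ref{thm:ex}]
\emph{Step 1: four eigenvalues that do not depend on the second derivative of the profile.}
Write $\RR^n=V\times\RR^{n-8}$, where $V$ is the space of traceless Hermitian $3\times3$ matrices with $|X|^2=\operatorname{tr}X^2$. Near $X_0=\operatorname{diag}(-1,0,1)$ the eigenvalues $\xi_1<\xi_2<\xi_3$ of $X$ are analytic functions. So are the gaps $s=\xi_2-\xi_1$ and $t=\xi_3-\xi_2$. For a smooth function $\varphi$ consider
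\[
\psi=\ln s+\varphi(t),\qquad q:=\varphi'(t).
\]
Unitary conjugation is an isometry preserving $\psi$, so we may compute at a diagonal $X$. There
\[
\xi_i(X+\tau H)=\xi_i+\tau H_{ii}+\tau^2\sum_{j\ne i}\frac{|H_{ij}|^2}{\xi_i-\xi_j}+O(\tau^3).
\]
Hence $\nabla\psi=\operatorname{diag}(-\frac1s,\frac1s-q,q)$ and
\begin{align*}
\nabla^2\psi(H)&=-\frac{(H_{22}-H_{11})^2}{s^2}+\varphi''(t)(H_{33}-H_{22})^2\\
&\quad+2k_1|H_{12}|^2+2k_2|H_{23}|^2+2k_3|H_{13}|^2,
\end{align*}
where
\[
k=(k_1,k_2,k_3)=\Big(\frac{2/s-q}s,\ \frac{2q-1/s}t,\ \frac{q+1/s}{s+t}\Big).
\]
Also $E:=\frac12|\nabla\psi|^2=s^{-2}-q/s+q^2$.

Restrict $A[\psi]$ to the hyperplane $\{H_{22}=H_{33}\}\times\RR^{n-8}$. On it the term with $\varphi''$ vanishes, and $d\psi\otimes d\psi$ cancels the first term of $\nabla^2\psi$. So the restriction has the eigenvalues
\[
y_0=-E\quad(n-7\ge2\text{ times}),\qquad y_j=k_j-E\quad(\text{twice each},\ j=1,2,3).
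\]
At $(s,t,q)=(1,1,\frac13)$ we have $k=(\frac53,-\frac13,\frac23)$. Thus $y_2<y_0<y_3<y_1$ near this point.

For $\lambda\in\RR^n$ with increasing rearrangement $\lambda_1\le\dots\le\lambda_n$, put
\[
\pi(\lambda)=(\lambda_4,\lambda_{n-1},\lambda_2,\lambda_{n-3}).
\]
Cauchy's interlacing theorem gives
\begin{equation}\label{pi}
\pi(\lambda(A[\psi]))=(y_0,y_1,y_2,y_3)=:y(s,t,q)
\end{equation}
whenever $(s,t,q)$ is near $(1,1,\frac13)$, regardless of the value of $\varphi''$.

\medskip\noindent\emph{Step 2: the cone.}
At $(1,1,\frac13)$ we compute
\[
\begin{array}{ll}
\partial_sk=(-\frac{11}3,\,1,\,-\frac56),&\qquad\partial_sE=-\frac53,\\[3pt]
\partial_tk=(0,\,\frac13,\,-\frac13),&\qquad\partial_tE=0,\\[3pt]
\partial_qk=(-1,\,2,\,\frac12),&\qquad\partial_qE=-\frac13 .
\end{array}
\]
The Jacobian determinant of $k$ is $-3$. So locally $E=\mathcal E(k)$ for an analytic function $\mathcal E$, and the table gives $\nabla\mathcal E=\frac1{81}(37,4,4)$ at the base point. The substitution $(s,t,q)\mapsto(cs,ct,q/c)$ multiplies both $k$ and $E$ by $c^{-2}$. Hence $\mathcal E$ extends to a conical neighbourhood as a homogeneous function of degree one. The function
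\[
\mathcal G(y)=y_0+\mathcal E(y_1-y_0,\,y_2-y_0,\,y_3-y_0)
\]
is then homogeneous of degree one and vanishes at each $y(s,t,q)$. Its gradient at $y(1,1,\frac13)$ is $\frac1{81}(36,37,4,4)$.

Choose an open convex cone $\mathcal C\subset\RR^4$ containing $y(1,1,\frac13)$ on which $\mathcal G$ is defined and has positive partial derivatives. Let $S=\{y\in\mathcal C:\mathcal G(y)=0\}$. No two points of $S$ differ by a vector of $(0,\infty)^4$. Define
\[
\Gamma=\{\lambda\in\RR^n:\pi(\lambda)\in S+(0,\infty)^4\}.
\]
This is an open symmetric cone with $\Gamma+\Gamma_n\subset\Gamma$. If $\pi(\lambda)\in S$, then $\lambda\notin\Gamma$, while $\lambda+\tau\one\in\Gamma$ for all $\tau>0$; so $\lambda\in\partial\Gamma$. In particular $\Gamma$ is an elliptic cone. By \eqref{pi}, there is $\varepsilon>0$ such that
\[
\lambda(A[\psi])\in\partial\Gamma\quad\text{wherever }|s-1|,\ |t-1|,\ |q-\tfrac13|\le\varepsilon .
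\]
At such points we also have $\operatorname{tr}A[\psi]\ge2\varphi''-C_2$, with a constant $C_2>0$ independent of $\varphi$.

\medskip\noindent\emph{Step 3: conclusion.}
Set
\[
\psi_0=\ln s+\frac t3+C_2(t-1)^2,\qquad\rho=\frac{\varepsilon t}2 .
\]
Let $\Omega$ be a ball about $(X_0,0)$ on which $|s-1|\le\varepsilon$, $|t-1|\le\varepsilon$ and $2C_2|t-1|\le\varepsilon/2$. If $f$ is smooth and $|f'|\le1$, then by Step 2 the function $\psi=\psi_0+f(\rho)$ is a classical solution of $\lambda(A[\psi])\in\partial\Gamma$ in $\Omega$. If $f$ is also convex, then $\operatorname{tr}A[\psi]>0$, and so $\lambda(A[\psi])\in\partial\Gamma\cap\Gamma_1\subset\partial(\Gamma\cap\Gamma_1)$.

Mollification preserves the Lipschitz bound and the convexity of $f$, and viscosity solutions are stable under uniform convergence \cite{CIL}. The theorem follows.
\end{proof}

\end{document}
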